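\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\T{\mathcal{T}}
\def\G{\mathcal{G}}
\def\A{\mathcal{A}}
\def\fa{\mathfrak{a}}
\def\fg{\mathfrak{g}}
\def\sk{\mathsf{k}}
\def\Diff{\operatorname{Diff}^\infty_m}
\def\dist{\operatorname{dist}}
\def\Hom{\operatorname{Hom}}
\def\Leb{\operatorname{Leb}}

\title{A Dolgopyat inequality without symmetry:\\ stable exponential mixing with center of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a smooth volume preserving partially hyperbolic diffeomorphism that is nearly conformal on its stable and unstable bundles and nearly isometric on its center. Assuming accessibility and an open non-integrability condition, we prove a Dolgopyat type inequality for $f$ and deduce exponential decay of correlations. The center may have any dimension. In particular, all small volume preserving perturbations of the time-one map of the frame flow of a closed hyperbolic manifold, and of two-block diagonal translations on compact quotients of $SL_n(\R)$, mix exponentially. So does a $C^3$-open and $C^1$-dense set of nearly conformal maps.
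\end{abstract}

\section{Introduction}

Dolgopyat \cite{D1} proved exponential mixing for Anosov flows with $C^1$ and jointly non-integrable strong foliations, by finding cancellations in twisted transfer operators. Liverani \cite{L} treated contact Anosov flows, and the method was adapted to semiflows over expanding Markov maps in \cite{BV,AGY}. Butterley \& Eslami \cite{BE} and Bruin \& Terhesiu \cite{BT} removed the Markov assumption for interval maps. One aim of \cite{BT} is to reach perturbations of a flow for which inducing is impractical. Tsujii \cite{T} and Tsujii \& Zhang \cite{TZ1} removed the smoothness of the foliations in dimension three. For compact group extensions, including frame flows, see \cite{D3,Si,CL}.

Each of these results uses a symmetry in the neutral direction, namely the flow itself or a compact group. Its representations index the twisted operators. Perturbing the time-one map as a diffeomorphism destroys the symmetry and the Markov structure. Ergodicity and mixing are known to survive, by work of Grayson, Pugh \& Shub \cite{GPS}, Pugh \& Shub \cite{PS1,PS2} and Burns \& Wilkinson \cite{BW}. Whether exponential mixing survives is a long-standing question, see \cite{W}. Open sets of exponentially mixing maps are known when the center is mostly contracting \cite{D2}. For a neutral center, the closest result is the recent theorem of Tsujii \& Zhang \cite{TZ2}. It covers volume preserving perturbations of the time-one map of a \emph{generic} Anosov flow in dimension three, where the center is one-dimensional.

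In this paper we prove stable exponential mixing with a neutral center of arbitrary dimension (Theorem~\ref{th-main}). The result applies to all small volume preserving perturbations of a family of algebraic systems (Corollary~\ref{cor-stable}), and to an open and dense set of maps in the class considered (Corollary~\ref{cor-dense}). We do need the stable and unstable rates to be pinched, so homogeneous maps with several distinct expansion rates are not covered. The rate of mixing that we obtain depends on the perturbation.

The main new ingredient is a bound on the additive energy of the graphs of Tsujii's templates (see Section~\ref{sec-new}).

\subsection{Specific examples}\label{sec:examples}

Let $G$ be a connected semisimple Lie group, $\Gamma$ a cocompact lattice and $\chi>0$. Let $a\in G$ be such that the eigenvalues of $\operatorname{Ad}a$ have moduli in $\{e^{-\chi},1,e^{\chi}\}$, with $e^\chi$ occurring in every simple ideal. Write $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$ accordingly. The subspace $\fg_{-1}\oplus[\fg_1,\fg_{-1}]\oplus\fg_1$ is an ideal, so $[\fg_1,\fg_{-1}]=\fg_0$. With a suitable right-invariant metric, the map $x\mapsto ax$ of $G/\Gamma$ therefore satisfies the hypotheses of Corollary~\ref{cor-stable}.

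Taking $G=SO_0(n,1)$ gives the time-one map of the frame flow of a closed hyperbolic $n$-manifold. Its center has dimension $1+\binom{n-1}{2}$. Taking $G=SL_{p+q}(\R)$ and $a=\operatorname{diag}(e^{qt}I_p,e^{-pt}I_q)$, $t>0$, gives a center of dimension $p^2+q^2-1$. Corollary~\ref{cor-stable} also applies to geodesic flows of closed hyperbolic manifolds, and hence to the original example of \cite{GPS}.

Corollary~\ref{cor-dense} applies near the product of a hyperbolic automorphism of $\mathbb T^2$ with the identity of any closed connected manifold of positive dimension.

\section{Set-up, notation, assumptions and results}

Let $M$ be a closed connected manifold, $m$ a smooth probability volume, and $f\in\Diff(M)$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to $L^2(m)$. We write $U\phi=\phi\circ f^{-1}$.

\subsection{Near conformality}

We call $f$ \emph{$\eps$-conformal} if there are a continuous invariant splitting $TM=E^u\oplus E^s\oplus E^c$ into non-zero bundles, a Riemannian metric and $\chi>0$ such that, for unit vectors $v$,
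\[
\chi^{-1}\log|Df\,v|\in
\begin{cases}
(1-\eps,1+\eps), & v\in E^u,\\
(-\eps,\eps), & v\in E^c,\\
(-1-\eps,-1+\eps), & v\in E^s.
\end{cases}
\]
This condition is $C^1$-open. We fix $\delta=1/100$ and assume $\eps\le\eps_0$, where $\eps_0$ is an absolute constant, small compared with $\delta$. Constants implied by $O(\eps)$ in an exponent are absolute. The positive constants $C,c,\kappa$ may depend on $f$ and may change from line to line.

We use the following standard facts, and their analogues for $f^{-1}$.
\begin{itemize}
\item[(S1)] The three bundles are $\theta$-H\"older with $\theta=1-O(\eps)$. The bundle $E^s$ is tangent to a foliation $W^s$ with uniformly smooth leaves \cite{HPS}.
\item[(S2)] In a foliation box of $W^s$, the conditional measures of $m$ have positive densities, H\"older on the box and Lipschitz along plaques.
\item[(S3)] For $q\in W^s(p)$ and $*\in\{u,s,c\}$ there are linear isomorphisms $H^*_{pq}:E^*_p\to E^*_q$ with $H^*_{qq'}H^*_{pq}=H^*_{pq'}$ and $Df\,H^*_{pq}=H^*_{fp,fq}Df$. On local leaves they are within $O(d(p,q)^\theta)$ of the identity in charts \cite{ASV}.
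\item[(S4)] There are diffeomorphisms $\iota_p:E^s_p\to W^s(p)$, uniformly smooth on bounded sets and tangent to the identity at $0$, such that $f\circ\iota_p=\iota_{fp}\circ Df$. If $q=\iota_p(y_0)$, then $\iota_p(y_0+y)=\iota_q(H^s_{pq}y)$ \cite{Sa,KS}.
\end{itemize}
We write $\nabla^s,\nabla^u$ for the weak gradients along the leaves.

\subsection{Accessibility}

We assume that $f$ is \emph{accessible}: any two points are joined by a path made of finitely many arcs in stable or unstable leaves. As $f$ is center bunched, it is then mixing \cite{BW}.

\subsection{Templates and the non-integrability condition}

Write vectors of $T_pM$ as $(x,y,z)\in E^u_p\oplus E^s_p\oplus E^c_p$. Let $\gamma^u_p,\gamma^s_p$ parametrize $\exp_p^{-1}W^u_{\rm loc}(p)$ and $\exp_p^{-1}W^s_{\rm loc}(p)$ as graphs over $E^u_p$ and $E^s_p$. We use the charts
\[
\Psi_p(x,y,z)=\exp_p\big(\gamma^u_p(x)+\gamma^s_p(y)+z\big).
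\]
In this chart the $x$-axis and the $y$-axis are the unstable and stable leaves of $p$. At the point $(0,y,0)$, the space $E^u$ is a graph over the $x$-coordinates. Let $Z^s_p(y)\in\Hom(E^u_p,E^c_p)$ be the $z$-component of this graph. In the same way, $Z^u_p(x)\in\Hom(E^s_p,E^c_p)$ is the $z$-slope of $E^s$ at $(x,0,0)$.

The next proposition, proved in Appendix~\ref{app-templ}, is a higher-dimensional form of the templates of \cite{T}.

\begin{prop}\label{prop-templ}
There are maps $\T^s_p:E^s_p\to\Hom(E^u_p,E^c_p)$ with the following properties.
\begin{itemize}
\item[(a)] $\T^s_p(y)=Z^s_p(y)+O(|y|^{2-O(\eps)})$ for small $y$.
\item[(b)] $\T^s_{fp}(Df\,y)\,Df|_{E^u_p}-Df\,\T^s_p(y)$ is linear in $y$.
\item[(c)] If $q=\iota_p(y_0)$, then $\T^s_q(H^s_{pq}y)H^u_{pq}-H^c_{pq}\T^s_p(y_0+y)$ is affine in $y$.
\item[(d)] $\T^s_p(y)$ is jointly continuous in $(f,p,y)$, for the $C^3$ topology on $f$. If $E^u$ is smooth, then $\T^s_p=DZ^s_p(0)$.
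\end{itemize}
\end{prop}

Applying this to $f^{-1}$ gives $\T^u_p:E^u_p\to\Hom(E^s_p,E^c_p)$. For $*\in\{s,u\}$ put
\[
\fa^*(p)=\{\xi\in(E^c_p)^*:\ \xi\T^*_p\text{ is linear}\}.
\]
By (b) and (c), the family of subspaces $\fa^s$ is invariant under $Df$ and under the maps $H^c_{pq}$. By (d) it has a closed graph. Call a non-zero $\xi\in\fa^s(p)\cap\fa^u(p)$ \emph{flat} if $\xi\T^u_p(x)y=\xi\T^s_p(y)x$ for all $x,y$. Our non-integrability condition is:
\begin{equation}\tag{NI}
\text{there is no flat covector,}\qquad\text{or}\qquad \fa^s(p)=\{0\}\text{ for some }p.
\end{equation}
By (d) and compactness, each alternative is $C^3$-open.

\subsection{Main result}

\begin{thm}\label{th-main}
There is an absolute constant $\eps_0>0$ with the following property. Let $f\in\Diff(M)$ be $\eps_0$-conformal and accessible, and suppose that {\rm(NI)} holds. Then for every $a\in(0,1]$ there are $C,\gamma>0$ such that
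\[
\Big|\int\phi\cdot\psi\circ f^n\,dm-\int\phi\,dm\int\psi\,dm\Big|\le Ce^{-\gamma n}\|\phi\|_{C^a}\|\psi\|_{C^a}
\]
for all $\phi,\psi\in C^a(M)$ and $n\ge0$.
\end{thm}

The following consequences are proved in Appendix~\ref{app-cor}.

\begin{cor}\label{cor-stable}
Let $f_0\in\Diff(M)$ be $\eps_0$-conformal with a smooth splitting. Suppose that at every point, the center components of the brackets of sections of $E^u$ with sections of $E^s$ span $E^c$. Then every $f\in\Diff(M)$ in a $C^3$-neighborhood of $f_0$ is exponentially mixing.
\end{cor}

\begin{cor}\label{cor-dense}
Exponential mixing holds on a $C^3$-open and $C^1$-dense subset of the $\eps_0$-conformal maps in $\Diff(M)$.
\end{cor}

\section{New ingredients of the proof}\label{sec-new}

In place of twisted operators we use a decomposition into scales. Let $\sk$ denote a fixed smooth radial probability density supported in the unit ball of a Euclidean space. For small $r>0$ put
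\[
\rho=r^{1+2\delta},\qquad \ell=r^{2+\delta},
\]
and define
\[
S_r\phi(w)=\iiint\sk(x)\sk(y)\sk(z)\,\phi\big(\exp_w(\rho x+\rho y+\ell z)\big)\,dx\,dy\,dz,
\qquad \Delta_r=S_{r/2}-S_r.
\]
The integral is over $E^u_w\times E^s_w\times E^c_w$. We also attach to $r$ a window of times:
\[
n_1=\lceil(1+\delta/8)\chi^{-1}\log(1/r)\rceil,\qquad n_2=\lfloor(1+\delta/4)\chi^{-1}\log(1/r)\rfloor,\qquad N=n_2-n_1.
\]

\begin{thm}[Dolgopyat type inequality]\label{th-dolg}
Under the assumptions of Theorem~\ref{th-main} there are $C,\kappa>0$ such that the following holds for all small $r$. If
\[
\|g\|_2,\ \|h\|_2\le1,\qquad \|\nabla^u(g\circ f^{n_2})\|_2,\ \|\nabla^s(h\circ f^{-n_2})\|_2\le r^{\delta/2},
\]
then $|\langle\Delta_rg,h\rangle|\le Cr^\kappa$.
\end{thm}

On a box of size $r\times r\times r^{2-\delta}$, the two foliations are close to a model that is invariant under translations in $z$. A Fourier transform in $z$ leads to oscillatory integrals with phase $\omega\big(\T^u_p(x)y-\T^s_p(y)x\big)$, where $\omega\in(E^c_p)^*$. No center foliation is used, which matters because it need not be absolutely continuous.

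If the direction of $\omega$ is close to both $\fa^s(p)$ and $\fa^u(p)$, then the phase is nearly bilinear and (NI) gives cancellation. Otherwise one of the templates is rough, and we show that its graph has small additive energy. That small energy implies cancellation is an idea of Dyatlov \& Zahl \cite{DZ}. As in \cite{T}, we first obtain a large gain at a bounded scale and then iterate with a bounded loss.

The templates may degenerate on a closed invariant set. We control this set through measures that are Gibbs states for both foliations, and such measures have full support by accessibility. Finally, Section~\ref{sec-main} passes from Theorem~\ref{th-dolg} to mixing by a renewal equation whose time step depends on the frequency. That step works however small $\kappa$ is compared with $\eps$.

\section{Towards the cancellation lemma: additive energy}\label{sec-energy}

In this section we write $\T=\T^s$, $\fa=\fa^s$ and $d=\dim E^s$, and $B$ denotes the unit ball. A \emph{parallelogram} is a quadruple with $y_1+y_2=y_3+y_4$. We give the set of parallelograms the measure $dy_1dy_3dy_4$. For a function $b$, put
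\[
\Box b=b(y_1)+b(y_2)-b(y_3)-b(y_4).
\]

\subsection{Rescaling}

Fix $p$. For $y\in E^s_p$ and $n\ge0$, let $q=\iota_p(y)$ and $q_n=q_n(y)=f^{-n}q$. Define
\[
\Lambda_{y,n}=(H^s_{pq})^{-1}Df^n|_{E^s_{q_n}},\qquad I_n(y)=y+\Lambda_{y,n}B.
\]
We call the ellipsoid $I_n(y)$ a \emph{cell of generation $n$}. By (S4),
\begin{equation}\label{eq-cell}
f^{-n}\iota_p(y+\Lambda_{y,n}a)=\iota_{q_n}(a).
\end{equation}
If $y'\in y+R\Lambda_{y,n}B$, then $\Lambda_{y',n}^{-1}\Lambda_{y,n}=H^s_{q_n(y)q_n(y')}$. This map and its inverse are bounded in terms of $R$ only. So nearby cells of one generation have comparable shapes. Also $I_{n+1}(y)\subset I_n(y)$, and the two have comparable volumes.

The cells are therefore the balls of a doubling quasi-metric, and the Lebesgue density theorem holds for them. Moreover, any bounded set can be covered by cells of a given generation, centered in the set, whose doubles have overlap at most $C$.

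\begin{lemma}\label{lem-rescale}
Let $\xi\notin\fa(p)$, and let $y$ range in a bounded set. For every $n$ there is a unit covector $\xi_n\perp\fa(q_n)$ such that, for all parallelograms $\mathbf a$ in $E^s_{q_n}$,
\[
|\Box(\xi_n\T_{q_n})(\mathbf a)|\le\frac{Ce^{\chi(1+2\eps)n}}{\dist(\xi,\fa(p))}\,|\Box(\xi\T_p)(y+\Lambda_{y,n}\mathbf a)|.
\]
\end{lemma}

\begin{proof}
Put $\Lambda^*=(H^*_{pq})^{-1}Df^n|_{E^*_{q_n}}$ for $*=u,c$. By Proposition~\ref{prop-templ}(b) and (c),
\[
\xi\T_p(y+\Lambda_{y,n}a)\Lambda^u=(\xi\Lambda^c)\T_{q_n}(a)+\text{(affine in $a$)}.
\]
The map $\xi\mapsto\xi\Lambda^c$ sends $\fa(p)$ onto $\fa(q_n)$. Hence $\xi\Lambda^c=\zeta+t\xi_n$, where $\zeta\in\fa(q_n)$, $\xi_n\perp\fa(q_n)$ is a unit covector, and $t\ge ce^{-\eps\chi n}\dist(\xi,\fa(p))$. The operation $\Box$ kills $\zeta\T_{q_n}$ and all affine terms. Finally, $\|\Lambda^u\|\le Ce^{\chi(1+\eps)n}$.
\end{proof}

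\subsection{Most times are good}

Let $\G^u$ be the set of invariant probabilities whose conditional measures on unstable plaques are absolutely continuous. These are the Gibbs $u$-states. We use two known facts.
\begin{itemize}
\item[(G1)] $\G^u$ is convex and weak$^*$ compact, and contains $m$. If $\nu\in\G^u$, then its conditional measures on plaques are equivalent to volume, its support is a union of unstable leaves, and almost all its ergodic components lie in $\G^u$ \cite[Section 11.2]{BDV}.
\item[(G2)] Let $v$ be continuous, with $\int v\,d\nu>0$ for all $\nu\in\G^u$. Then
\[
\Leb_D\Big\{\sum_{j<n}v\circ f^j\le0\Big\}\le Ce^{-cn},
\]
uniformly over unstable discs $D$ of bounded size. This is the large deviation theorem for Gibbs $u$-states, see \cite{CYZ}.
\end{itemize}
Let $\G^s$ be the corresponding set for $f^{-1}$, and put $\G=\G^u\cap\G^s$. By (G1) and accessibility, almost every ergodic component of a measure in $\G$ has full support.

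Let $O$ be the set where $\dim\fa$ is minimal. It is open and invariant, and $\fa$ is continuous on it. So $\nu(O)=1$ for all $\nu\in\G$. In particular $O$ is dense.

\begin{lemma}\label{lem-null}
Let $\nu\in\G$. For $\nu$-almost every $p$ and all $\xi\notin\fa(p)$, the function $\Box(\xi\T_p)$ is non-zero on almost every parallelogram.
\end{lemma}

\begin{proof}
Fix a compact set $O'\subset O$ with non-empty interior. The backward orbit of $\nu$-almost every point visits $O'$ infinitely often. Since $\nu\in\G^s$, for $\nu$-almost every $p$ the same holds for Lebesgue almost every point of $W^s(p)$. Fix such a $p$, and put $b=\xi\T_p$.

Suppose that $\Box b=0$ on a set of triples $(y_1,y_3,y_4)$ of positive measure. The sets
\[
(y_1+\Lambda B)\times(y_3+\Lambda B)\times(y_4+\Lambda B),\qquad\Lambda=\Lambda_{y_1,n},
\]
are again the balls of a doubling quasi-metric. So we can choose a density point for which $q_n(y_1)\in O'$ infinitely often. Let $a,a',a''$ be uniformly distributed in any fixed ball. With probability tending to $1$ as $n\to\infty$,
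\[
b(y_1+\Lambda a)+b\big(y_2+\Lambda(a'+a''-a)\big)=b(y_3+\Lambda a')+b(y_4+\Lambda a'').
\]
Replace $(a,a')$ by $(a+e,a'+e)$, with $e$ also random, and subtract. This gives
\[
b(y_1+\Lambda(a+e))-b(y_1+\Lambda a)=b(y_3+\Lambda(a'+e))-b(y_3+\Lambda a').
\]
The right side does not involve $a$. Hence, in each fixed ball, $\Box[b(y_1+\Lambda\,\cdot)]$ vanishes on a proportion of the parallelograms that tends to $1$. By Lemma~\ref{lem-rescale}, so does $\Box(\xi_n\T_{q_n})$.

Pass to a limit along the visits to $O'$. We obtain $q'\in O'$ and a unit covector $\xi'\perp\fa(q')$ with $\Box(\xi'\T_{q'})\equiv0$. Since $\xi'\T_{q'}$ is continuous and vanishes at $0$, it is linear. So $\xi'\in\fa(q')$, a contradiction.
\end{proof}

\begin{lemma}\label{lem-good}
For every $\eta>0$ there are $\sigma>0$, a set $V\subset M$ and continuous functions $v_u,v_s$ with the following properties.
\begin{itemize}
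\item[(i)] If $q\in V$ and $\xi\perp\fa(q)$ is a unit covector, then the parallelograms in $3B$ on which $|\Box(\xi\T_q)|\le\sigma$ have measure less than $\eta$.
\item[(ii)] $v_u+v_s+\frac34\le1_V$.
\item[(iii)] $\int v_u\,d\nu>0$ for all $\nu\in\G^u$, and $\int v_s\,d\nu>0$ for all $\nu\in\G^s$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V_\sigma$ be the set of $q\in O$ that satisfy (i). The measure in (i) is upper semicontinuous in $(q,\xi)$, so $V_\sigma$ is open. These sets increase as $\sigma\downarrow0$. By Lemma~\ref{lem-null} and compactness of the sphere of covectors, their union has full measure for every $\nu\in\G$. As $\G$ is compact, there are $\sigma$ and a continuous $v\le1_{V_\sigma}$ with $\int v\,d\nu>\frac34$ on $\G$. Put $V=V_\sigma$.

The compact convex set
\[
\Big\{\Big(\nu_1-\nu_2,\ \int(v-\tfrac34)\,d\nu_1\Big):\ \nu_1\in\G^u,\ \nu_2\in\G^s\Big\}
\]
is disjoint from $\{0\}\times(-\infty,0]$. By the Hahn--Banach theorem there are $\psi\in C(M)$ and $t\ge0$ such that
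\[
\int\psi\,d(\nu_1-\nu_2)+t\int(v-\tfrac34)\,d\nu_1>0\qquad\text{for all }\nu_1\in\G^u,\ \nu_2\in\G^s.
\]
Taking $\nu_1=\nu_2=m$ shows that $t>0$, so we may assume $t=1$. After adding a suitable constant to $\psi$, the functions $v_u=\psi+v-\frac34$ and $v_s=-\psi$ satisfy (ii) and (iii).
\end{proof}

\subsection{Decay of the energy}

Fix a probability density $\varpi$ on $E^u_p$ that is radial, positive on the closed unit ball, and whose Fourier transform $\hat\varpi$ is non-negative and supported in the unit ball. Let $\xi$ be a unit covector, $b=\xi\T_p$ and $\tau>0$. For bounded $\phi$ with compact support in $E^s_p$, define
\[
F_\phi(x,\vartheta)=\int\phi(y)\,e^{i(\vartheta\cdot y-b(y)x/\tau)}\,dy,\qquad
[\phi]^4=(2\pi)^{-d}\iint|F_\phi|^4\,\varpi(x)\,dx\,d\vartheta.
\]
Then $[\,\cdot\,]$ is a norm, and
\begin{equation}\label{eq-energy}
[\phi]^4=\int\phi(y_1)\phi(y_2)\overline{\phi(y_3)\phi(y_4)}\;\hat\varpi(\Box b/\tau),
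\end{equation}
where the integral is over parallelograms. Hence $|\phi|\le\phi'$ implies $[\phi]\le[\phi']$, and $[1_E]^4\le|E|^3$. By H\"older's inequality, the four-linear form in \eqref{eq-energy} is bounded by the product of the four norms.

Suppose that the functions $\phi_i$ are supported in ellipsoids whose doubles have overlap at most $C$. Then
\begin{equation}\label{eq-tvv}
\Big[\sum_i\phi_i\Big]^{4/3}\le C\sum_i[\phi_i]^{4/3},
\end{equation}
with a constant independent of the shapes of the ellipsoids. This is the orthogonality lemma of \cite{TVV}. To see it, take smooth cut-offs $\psi_i$ adapted to the ellipsoids. The map $(F_i)\mapsto\sum_i\hat\psi_i*_\vartheta F_i$ is bounded from $\ell^2L^2$ to $L^2$ and from $\ell^1L^\infty$ to $L^\infty$. By interpolation it is bounded from $\ell^{4/3}L^4$ to $L^4$.

The number $\eta$ in Lemma~\ref{lem-good} will be fixed in the next proof, depending only on $f$. For a function $v$ put $\bar v=N^{-1}\sum_{n_1<j\le n_2}v\circ f^{-j}$. Let
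\[
Y=\{y\in E^s_p:\ |y|\le5r\},\qquad Y^*=\{y\in Y:\ \bar v_u(\iota_py)\ge-\tfrac18\}.
\]

\begin{prop}\label{prop-energy}
If $r$ is small, $\dist(\xi,\fa(p))\ge r^{\delta/4}$ and $\tau\le r^{1+3\delta/4}$, then $[1_{Y^*}]^4\le Cr^\kappa|Y|^3$.
\end{prop}

\begin{proof}
Cells of generation at least $n_1$ centered in $Y$ have diameter at most $r$. Cover $Y$ by cells of generation $n_1$, and apply \eqref{eq-cell} and (G2) for $f^{-1}$. This shows that the set of $y\in Y$ with $\bar v_s(\iota_py)<-\frac18$ has measure at most $Ce^{-cN}|Y|$. By the bound $[1_E]^4\le|E|^3$ we may discard it. For every remaining $y\in Y^*$, Lemma~\ref{lem-good}(ii) gives $q_j(y)\in V$ for at least half of the times $j\in(n_1,n_2]$.

Let $L$ be a large integer, chosen below. Fix times $j_1<\dots<j_k$ in $(n_1,n_2]$ with gaps at least $L$, and put
\[
E=\{y\in Y:\ q_{j_i}(y)\in V\text{ for }1\le i\le k\},\qquad
\gamma_i=\sup_{y\in E}\frac{[1_{E\cap I_{j_i}(y)}]^{4/3}}{|I_{j_i}(y)|}.
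\]
Clearly $\gamma_k\le1$. We claim that
\begin{equation}\label{eq-step}
\gamma_i\le C_1\eta^{1/3}\gamma_{i+1},
\end{equation}
where $C_1$ does not depend on $\eta$, $V$ or $L$.

Fix $y\in E$, and put $j=j_i$ and $I=I_j(y)$. In the coordinate $a=\Lambda_{y,j}^{-1}(\cdot-y)$, cut $I$ by a lattice of cubes $Q$ of small side $s$. The functions $\xi'\T_q$, with $q\in M$ and $|\xi'|=1$, are equicontinuous on $3B$. Choose $s$, depending on $\sigma$, so that they all oscillate by less than $\sigma/8$ on sets of diameter $10ds$. Then choose $L$ so large that cells of generation at least $j+L$ centered in $I$ have diameter at most $s$ in the coordinate $a$.

Cover $E\cap I\cap Q$ by cells of generation $j_{i+1}$, centered in this set, whose doubles have bounded overlap. Their total volume is at most $C|Q|$. By \eqref{eq-tvv} and monotonicity,
\begin{equation}\label{eq-cube}
[1_{E\cap I\cap Q}]^{4/3}\le C\gamma_{i+1}|Q|.
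\end{equation}

Now expand $[1_{E\cap I}]^4$ into quadruples of cubes, using \eqref{eq-energy}. A quadruple contributes only if it contains a parallelogram with $|\Box b|\le\tau$. On such a parallelogram, Lemma~\ref{lem-rescale} gives
\[
|\Box(\xi_j\T_{q_j})|\le Ce^{\chi(1+2\eps)n_2}\,r^{-\delta/4}\,\tau\le Cr^{\delta/4-O(\eps)}\le\sigma/2.
\]
By the choice of $s$, we then have $|\Box(\xi_j\T_{q_j})|\le\sigma$ on every parallelogram whose vertices $y_1,y_3,y_4$ lie in the corresponding three cubes. Three cubes leave only boundedly many choices for the fourth. Since $q_j\in V$, at most $C\eta s^{-3d}$ quadruples contribute. By \eqref{eq-cube}, each contributes at most $(C\gamma_{i+1}|Q|)^3$. As $|Q|\le Cs^d|I|$, we get $[1_{E\cap I}]^4\le C\eta\gamma_{i+1}^3|I|^3$. This proves \eqref{eq-step}.

Fix $\eta$ so that $(C_1\eta^{1/3})^{3/4}\le1/16$. This determines $V,\sigma,s$ and $L$. Covering $E$ by cells of generation $j_1$ and using \eqref{eq-tvv} and \eqref{eq-step}, we obtain
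\[
[1_E]\le C16^{-k}|Y|^{3/4}.
\]
For each remaining point of $Y^*$, some residue class modulo $L$ contains at least $N/(2L)$ times $j$ with $q_j\in V$. So these points are covered by at most $L2^{N/L+1}$ sets $E$, each with $k\ge N/(2L)$. By the triangle inequality their indicator has norm at most $C2^{-N/L}|Y|^{3/4}$. Since $N\ge c\log(1/r)$, the proposition follows.
\end{proof}

\section{Cancellation lemma}

Apply Section~\ref{sec-energy} also to $f^{-1}$. This gives the ball $X=\{x\in E^u_p:|x|\le5r\}$ and a subset $X^*\subset X$. The latter is defined by the forward averages of a continuous function that has positive integral on all of $\G^s$. Give $X$ and $Y$ normalized Lebesgue measure. For $\omega\in(E^c_p)^*$ define $K:L^2(Y)\to L^2(X)$ by
\[
K\phi(x)=\frac1{|Y|}\int_Ye^{i\omega(\T^u_p(x)y-\T^s_p(y)x)}\phi(y)\,dy.
\]
By Proposition~\ref{prop-templ}(a) and (S1), on balls of radius $O(r)$ about the origin both templates satisfy
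\begin{equation}\label{eq-holder}
|\T_p(y)-\T_p(y')|\le C|y-y'|^\theta+Cr^{2-O(\eps)}.
\end{equation}

\begin{lemma}\label{lem-canc}
If $p\in O$ and $r^{-2-3\delta/4}\le|\omega|\le r^{-2-5\delta/4}$, then
\[
\min\{\|K1_{Y^*}\|,\ \|1_{X^*}K\|\}\le Cr^\kappa.
\]
\end{lemma}

\begin{proof}
Put $\xi=\omega/|\omega|$.

{\bf Case 1:} $\dist(\xi,\fa^s(p))\ge r^{\delta/4}$. Take $\tau=(5r|\omega|)^{-1}\le r^{1+3\delta/4}$. Let $|\phi|\le1_{Y^*}$. Then
\[
|K\phi(5rx)|\le|Y|^{-1}\sup_\vartheta|F_\phi(x,\vartheta)|.
\]
Since $\phi$ is supported in $Y$, Bernstein's inequality gives $\sup_\vartheta|F_\phi|^4\le C|Y|\int|F_\phi|^4d\vartheta$. Integrate over $|x|\le1$ and use Proposition~\ref{prop-energy}:
\[
\|K\phi\|_{L^4(X)}^4\le C|Y|^{-3}[1_{Y^*}]^4\le Cr^\kappa.
\]
So $K1_{Y^*}$ has norm at most $Cr^{\kappa/4}$ from $L^\infty$ to $L^1$. Its norm from $L^1$ to $L^\infty$ is at most $1$. Interpolation gives the bound on $L^2$.

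{\bf Case 2:} $\dist(\xi,\fa^u(p))\ge r^{\delta/4}$. The same argument, for $f^{-1}$ and $K^*$, bounds $1_{X^*}K$.

{\bf Case 3:} there are $\zeta\in\fa^s(p)$ and $\zeta'\in\fa^u(p)$ within $r^{\delta/4}$ of $\xi$. As $p\in O$, the second alternative in (NI) fails, so there is no flat covector. By compactness, for small $r$ the bilinear form
\[
\Omega(x,y)=\zeta'\T^u_p(x)y-\zeta\T^s_p(y)x
\]
has norm at least $c$, uniformly in $p$ and $\xi$.

Cut $X$ and $Y$ by lattices of cubes of side $r'$, where $|\omega|r'^2=r^{-\delta/8}$. Then $r^{1+\delta}\le r'\le r$. On a pair of cubes with centers $x_0,y_0$, we drop from the phase the terms that depend on $x$ only or on $y$ only. By \eqref{eq-holder}, what remains is $|\omega|\,\Omega(x-x_0,y-y_0)$ up to an error
\[
C|\omega|\,r^{\delta/4}\,r'\big(r'^\theta+r^{2-O(\eps)}\big)\le Cr^{\delta/8-O(\eps)}.
\]
By Plancherel's theorem in one variable, the operator with this bilinear phase has norm at most $C(|\omega|r'^2)^{-1/2}=Cr^{\delta/16}$ between the normalized $L^2$ spaces of the cubes. Summing over pairs of cubes gives $\|K\|\le Cr^{\delta/16}$.
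\end{proof}

\section{Proof of Theorem~\ref{th-dolg}}

\subsection{Averaging over short discs}

For $*\in\{s,u\}$, let $e^*_w$ be the exponential map of the leaf $W^*(w)$. Put
\[
A^*_r\phi(w)=\int_{E^*_w}\sk(a)\,\phi(e^*_w(ra))\,da.
\]
Denote adjoints in $L^2(m)$ by $\dagger$. By (S2), the kernel of $(A^*_r)^\dagger$ along a leaf is that of $A^*_r$ multiplied by $1+O(r)$. Hence
\[
\|(A^u_r)^\dagger g-g\|_2\le Cr(\|g\|_2+\|\nabla^ug\|_2)\le Cr,
\]
and similarly for $h$. We show below that the operators $S_r$ are uniformly bounded on $L^2$. It is therefore enough to bound $\langle\mathcal Bg,h\rangle$, where $\mathcal B=A^s_r\Delta_r(A^u_r)^\dagger$. In terms of kernels with respect to $m$,
\begin{equation}\label{eq-kernel}
\mathcal B(w,w')=\iint\sk(a)\sk(a')\,\Delta_r\big(e^s_w(ra),e^u_{w'}(ra')\big)\,da\,da'.
\end{equation}

\subsection{The local model}

Consider the boxes
\[
Q_p(R)=\Psi_p\{|x|,|y|\le Rr,\ |z|\le Rr^{2-\delta}\}.
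\]
The splitting varies by $O(r^\theta)$ over such a box, and $r^{1+\theta}\ll r^{2-\delta}$. So $p'\in Q_p(R)$ implies $Q_{p'}(R)\subset Q_p(CR)$, and vice versa. Hence we can cover $M$ by boxes $Q_p(1)$ with $p\in O$, in such a way that the boxes $Q_p(4)$ have bounded overlap.

Split $h=\sum_ph_p$ into pieces with disjoint supports contained in the $Q_p(1)$, and put $g_p=1_{Q_p(4)}g$. Then $\langle\mathcal Bg,h\rangle=\sum_p\langle\mathcal Bg_p,h_p\rangle$. From now on we work in the chart $\Psi_p$. There $m$ is a constant multiple of Lebesgue measure, up to a factor $1+O(r)$.

Let $\tilde S_r$ be Euclidean convolution with the product of the densities $\sk$ at the scales $(\rho,\rho,\ell)$. Let $\mu_r$ be the normalized indicator of the box $\{|x|,|y|\le3\rho,\ |z|\le3\ell\}$. For $w\in Q_p(5)$, the coordinates used to define $S_r$ at $w$ differ from the chart coordinates by $O(\rho r^\theta)=O(\ell r^{\delta-O(\eps)})$. So the kernels of $S_r$ and $\tilde S_r$ differ by at most $Cr^{\delta/2}\mu_r(w'-w)$. In particular $\|S_r\|_{L^2\to L^2}\le C$.

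Next we straighten the leaves. The stable leaf through $w=(x,y,z)\in Q_p(4)$ is a graph over the $y$-coordinates, with bounded third derivatives. On the $y$-axis the slope of $E^s$ is zero. By (S1), over the ball $|y|\le r^{1/2}$ the leaf stays within $Cr$ of that axis and has slope $O(r^\theta)$. By interpolation, its second derivatives there are $O(r^{1/2-O(\eps)})$.

The leaf crosses $\{y=0\}$ within $Cr^{2-\delta}$ of $(x,0,0)$. Consequently its $z$-slope over $|y|\le5r$ equals $\T^u_p(x)+O(r^{3/2-O(\eps)})$. Identify $E^s_w$ with $E^s_p$ by an isometry that is $O(r^\theta)$-close to the coordinate projection. We obtain
\[
e^s_w(ra)=\big(x,\ y+ra,\ z+\T^u_p(x)ra\big)+\big(O(r^{2-O(\eps)}),\,O(r^{2-O(\eps)}),\,O(r^{5/2-O(\eps)})\big).
\]
In the same way, $e^u_w(ra)$ equals $(x+ra,\,y,\,z+\T^s_p(y)ra)$ up to errors of the same size. These errors are smaller than $(\rho,\rho,\ell)$ by a factor $r^{1/3}$.

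Cut off the templates smoothly outside $X$ and $Y$. Let $\tilde A^s,\tilde A^u$ be the averages over $a$ of these two model translations, and put
\[
\tilde{\mathcal B}=\tilde A^s(\tilde S_{r/2}-\tilde S_r)\tilde A^u.
\]
The model translations preserve Lebesgue measure, and $\tilde A^s,\tilde A^u$ are self-adjoint. By \eqref{eq-kernel}, the kernels of $\mathcal B$ and $\tilde{\mathcal B}$ differ on $Q_p(1)\times Q_p(4)$ by at most $Cr^{\delta/2}$ times the kernel of $\tilde A^s(\mu_r*)\tilde A^u$. That operator is a contraction. So we may replace $\mathcal B$ by $\tilde{\mathcal B}$, with an error $Cr^{\delta/2}\|g_p\|_2\|h_p\|_2$.

\subsection{The exceptional sets}

Let $Z=\{\bar v_u\le0\}$. By (G2), the set $f^{-n_2}Z$ has measure at most $Ce^{-cN}$ in every unstable plaque. The Poincar\'e inequality on plaques, applied to $g\circ f^{n_2}$, gives
\[
\|1_Zg\|_2\le C\big(e^{-cN/2}+\|\nabla^u(g\circ f^{n_2})\|_2\big)\le Cr^\kappa.
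\]
A point $w=(x,y,z)\in Q_p(4)$ lies on the local unstable leaf of a point within $Cr^{2-\delta}$ of $\iota_p(y)$. Therefore, for $0\le j\le n_2$,
\[
d(f^{-j}w,f^{-j}\iota_p(y))\le Cr+Cr^{2-\delta}e^{\chi(1+\eps)n_2}\le r^{1/2}.
\]
By uniform continuity of $v_u$, for small $r$ the condition $y\notin Y^*$ implies $w\in Z$. So replacing each $g_p$ by $1_{Y^*}(y)g_p$ costs $Cr^\kappa$ in total. By symmetry, so does replacing each $h_p$ by $1_{X^*}(x)h_p$.

By the Cauchy--Schwarz inequality and the bounded overlap of the boxes, it remains to prove that
\begin{equation}\label{eq-model}
\|1_{X^*\cap\{|x|\le r\}}\ \tilde{\mathcal B}\ 1_{Y^*\cap\{|y|\le4r\}}\|\le Cr^\kappa.
\end{equation}

\subsection{Fourier transform in the center}

The operator in \eqref{eq-model} commutes with translations in $z$. Let $\omega$ be the frequency dual to $z$, and let $\sk_r$ be $\sk$ rescaled to radius $r$. At frequency $\omega$, the operators $\tilde A^s$ and $\tilde A^u$ become the contractions
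\begin{align*}
a^s\phi(x,y)&=\int\sk_r(y'-y)\,e^{i\omega\T^u_p(x)(y'-y)}\phi(x,y')\,dy',\\
a^u\phi(x,y)&=\int\sk_r(x'-x)\,e^{i\omega\T^s_p(y)(x'-x)}\phi(x',y)\,dx'.
\end{align*}
The operator $\tilde S_{r/2}-\tilde S_r$ becomes a Fourier multiplier $\beta(\rho D_x,\rho D_y,\ell\omega)$, where $\beta$ is a fixed Schwartz function with $\beta(0)=0$. There are three ranges of $\omega$.

{\bf High frequencies:} $\ell|\omega|\ge r^{-\delta/4}$. The multiplier is then $O(r^{\delta/4})$.

{\bf Low frequencies:} $\ell|\omega|\le r^{\delta/4}$. Write the multiplier as $\beta_1\cdot\rho D_x+\rho D_y\cdot\beta_2+\ell\omega\cdot\beta_3$, with bounded multipliers $\beta_i$. The templates are $O(r^\theta)$, so
\[
\|\rho D_xa^u\|+\|a^s\rho D_y\|\le C\rho\,(r^{-1}+|\omega|r^\theta)\le C(r^{2\delta}+\ell|\omega|).
\]
Hence $\|a^s\beta a^u\|\le Cr^{\delta/4}$.

{\bf The remaining frequencies.} These are the ones in Lemma~\ref{lem-canc}. The multiplier is an integral of translations of length $O(\rho)$, against a measure of total variation at most $2$. By \eqref{eq-holder}, such a translation commutes with $a^s$ and with $a^u$ up to an error
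\[
C|\omega|r\big(\rho^\theta+r^{2-O(\eps)}\big)\le Cr^{\delta/2}.
\]
Suppose that $\|K1_{Y^*}\|\le Cr^\kappa$. Move the translation to the left of $a^s$. It then suffices to bound $1_Xa^sa^u1_{Y^*}$. The kernel of $a^sa^u$ from $(x',y')$ to $(x,y)$ is
\[
\Big(\sk_r(x'-x)\,e^{-i\omega\T^u_p(x)y}\Big)\;e^{i\omega(\T^u_p(x)y'-\T^s_p(y')x)}\;\Big(\sk_r(y'-y)\,e^{i\omega\T^s_p(y')x'}\Big).
\]
For fixed $(x',y)$, this is the kernel of $K$ multiplied by a function of $x$ and a function of $y'$. These are bounded by $C/|X|$ and $C/|Y|$ respectively. The variables $x'$ and $y$ range over balls of radius $6r$, so integrating in them gives
\[
\|1_Xa^sa^u1_{Y^*}\|\le C\|K1_{Y^*}\|\le Cr^\kappa.
\]
If instead $\|1_{X^*}K\|\le Cr^\kappa$, move the translation to the right of $a^u$ and argue in the same way.

This proves \eqref{eq-model}, and with it Theorem~\ref{th-dolg}.\qed

\section{Proof of Theorem~\ref{th-main}}\label{sec-main}

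\subsection{A renewal equation}

Take a smooth partition of unity $(\chi_i)$ subordinate to finitely many foliation boxes of $W^s$. Let $\mathbb E_i$ be the conditional expectation on the plaques of the $i$-th box. Choose H\"older functions $b_i\ge0$, compactly supported in each plaque, with $\mathbb E_ib_i=1$. Put
\[
\A\phi=\sum_ib_i\,\mathbb E_i(\chi_i\phi),\qquad\text{so that}\qquad\A^\dagger h=\sum_i\chi_i\,\mathbb E_i(b_ih).
\]
By (S2), $\A$ is bounded on $L^2$, and from $C^1$ to $C^\alpha$ for some $\alpha>0$. The functions $\mathbb E_i(b_ih)$ are constant on plaques. This and the Poincar\'e inequality give
\[
\|\nabla^s\A^\dagger h\|_2\le C\|h\|_2,\qquad
\|(1-\A^\dagger)h\|_2+\|\nabla^s(1-\A^\dagger)h\|_2\le C\|\nabla^sh\|_2.
\]

It suffices to prove the theorem for a power of $f$, which satisfies the same hypotheses. So we may assume that $J=U^{-1}(1-\A^\dagger)$ contracts the seminorm $\|\nabla^s\cdot\|_2$ by a factor $\frac12$. Then $\|J^jh\|_2\le C2^{-j}\|\nabla^sh\|_2$ for $j\ge1$.

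Fix $g\in C^1$ with $\int g\,dm=0$ and $\|g\|_{C^1}\le1$. Put $g_n=\A U^ng$ for $n\in\mathbb Z$. Iterating the identity $\langle U^ng,h\rangle=\langle g_n,h\rangle+\langle U^{n-1}g,Jh\rangle$ gives
\begin{equation}\label{eq-corr}
\langle U^ng,h\rangle=\sum_{j\ge0}\langle g_{n-j},J^jh\rangle.
\end{equation}
Apply this at time $n-T$ with $h=U^{-T}\A^\dagger\psi$. For every $T\ge0$ we obtain
\begin{equation}\label{eq-renewal}
g_n=\A U^Tg_{n-T}+\sum_{j\ge1}R_{T,j}\,g_{n-T-j},\qquad\|R_{T,j}\|_{L^2\to L^2}\le C2^{-j}e^{-\chi T/2},
\end{equation}
where $R_{T,j}=(J^jU^{-T}\A^\dagger)^\dagger$.

\subsection{Contraction of high frequencies}

Let $P_t$ be the spectral projection of the Laplacian of $(M,m)$ onto the eigenvalues at most $e^{2t}$. Put $c_0=\delta\chi/100$.

\begin{lemma}\label{lem-high}
For every $L$ there are $C,\kappa_1>0$ with the following property. If $0\le n\le Lt$, $\|\phi\|_2\le1$ and $\|\phi\|_{C^1}\le e^{c_0n}$, then
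\[
\|(1-P_t)\A U^n\phi\|_2\le Ce^{-\kappa_1t}.
\]
\end{lemma}

\begin{proof}
Let $n$ be large, and put $n'=\lceil n/2\rceil$ and $T=n-n'$. We first find $\phi'$ such that
\begin{equation}\label{eq-halve}
\|\phi'\|_2\le C,\qquad\|\phi'\|_{C^1}\le e^{c_0n'},\qquad\|\A U^n\phi-\A U^{n'}\phi'\|_2\le Ce^{-\kappa n}.
\end{equation}
Let $\tilde g=U^T\phi$ and $h=U^{-n'}\A^\dagger\psi$, where $\|\psi\|_2\le1$. Put $r_1=e^{-\chi T/(1+\delta)}$. The Lipschitz constant of $\tilde g$ is at most $Ce^{c_0n+\chi(1+\eps)T}$. Therefore
\[
\|\tilde g-S_{r_1}\tilde g\|_\infty\le Cr_1^{1+2\delta}e^{c_0n+\chi(1+\eps)T}\le Ce^{-\delta\chi T/2}.
\]
For $r\ge r_1$ we have $n_2(r)\le(1-0.74\,\delta)T$. Hence
\[
\|\nabla^u(\tilde g\circ f^{n_2})\|_2+\|\nabla^s(h\circ f^{-n_2})\|_2\le Ce^{c_0n-\chi(1-\eps)(T-n_2)}\le r^{\delta/2}.
\]
So Theorem~\ref{th-dolg} applies for all small $r\ge r_1$.

Choose $r_0=2^jr_1$ comparable to $e^{-c_1n}$, with $c_1>0$ small. Summing over the dyadic scales between $r_1$ and $r_0$ gives
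\[
|\langle\tilde g-S_{r_0}\tilde g,h\rangle|\le Ce^{-\kappa n}.
\]
The kernel of $S_{r_0}$ is $\theta$-H\"older with norm at most $r_0^{-C}$. So a mollification $\phi'$ of $S_{r_0}\tilde g$ satisfies $\|\phi'-S_{r_0}\tilde g\|_\infty\le r_0$ and $\|\phi'\|_{C^1}\le r_0^{-C}$. For $c_1$ small enough, this gives \eqref{eq-halve}.

Now iterate \eqref{eq-halve} until the time drops to some $n''\le c_2t$. The number of steps is bounded in terms of $L/c_2$, and the total error is at most $Ce^{-\kappa c_2t}$. The resulting function $\A U^{n''}\phi''$ has $C^\alpha$ norm at most $Ce^{Cc_2t}$. Since $\|(1-P_t)\psi\|_2\le Ce^{-\alpha t/2}\|\psi\|_{C^\alpha}$, a small choice of $c_2$ completes the proof.
\end{proof}

\subsection{Completing the argument}

Put $t_k=2^k$, $\Pi_0=P_{t_0}$ and $\Pi_k=P_{t_k}-P_{t_{k-1}}$ for $k\ge1$. Let $T_k=Lt_k$, where the integer $L$ is so large that $\|P_{t_{k+1}}\|_{L^2\to C^1}\le e^{c_0T_k}$ for all $k$. By Lemma~\ref{lem-high}, there is $\kappa_2\in(0,\min\{\alpha,\chi/2\})$ such that
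\begin{equation}\label{eq-bands}
\|\Pi_k\A U^{T_k}P_{t_{k+1}}\|_{L^2\to L^2}\le Ce^{-\kappa_2t_k},\qquad
\|\Pi_kg_n\|_2\le Ce^{-\kappa_2t_k}\quad(0\le n\le T_k).
\end{equation}
Put $\lambda=\kappa_2/4$ and $\gamma=\min\{\lambda/L,\,1/2\}$. Let $\mathcal X\subset L^2$ be the Banach space with norm
\[
\|\psi\|_{\mathcal X}=\sup_ke^{\lambda t_k}\|\Pi_k\psi\|_2.
\]
For $|\zeta|<e^\gamma$ define
\[
\mathcal K(\zeta)=\sum_{k\ge0}\zeta^{T_k}\,\Pi_k\Big(\A U^{T_k}+\sum_{j\ge1}\zeta^jR_{T_k,j}\Big).
\]
We have $\|(1-P_{t_{k+1}})\psi\|_2\le Ce^{-4\lambda t_k}\|\psi\|_{\mathcal X}$. Together with \eqref{eq-renewal} and \eqref{eq-bands}, this shows that the $k$-th term has norm on $\mathcal X$ at most
\[
Ce^{\lambda t_k+\gamma T_k}\big(e^{-\kappa_2t_k}+e^{-4\lambda t_k}+e^{-\chi T_k/2}\big)\le Ce^{-2\lambda t_k}.
\]
Each term has finite rank. So $\mathcal K$ is an analytic family of compact operators on $\mathcal X$, and $\mathcal K(0)=0$. By the analytic Fredholm theorem, $(1-\mathcal K)^{-1}$ is meromorphic on $|\zeta|<e^\gamma$.

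Let $G(\zeta)=\sum_{n\ge0}\zeta^ng_n$. It is analytic with values in $L^2$ for $|\zeta|<1$. It is analytic with values in $\mathcal X$ near $0$, because $\|g_n\|_{\mathcal X}\le C\|g_n\|_{C^\alpha}\le Ce^{Cn}$. Write $(1-\mathcal K)G=\sum_n\zeta^nF_n$. By \eqref{eq-renewal} with $T=T_k$,
\[
\Pi_kF_n=\begin{cases}
\Pi_kg_n,& n<T_k,\\[1mm]
\Pi_k\sum_{j>n-T_k}R_{T_k,j}\,g_{n-T_k-j},& n\ge T_k.
\end{cases}
\]
Hence \eqref{eq-renewal} and \eqref{eq-bands} give $\|F_n\|_{\mathcal X}\le Ce^{-\gamma n}$. So $G$ extends meromorphically to $|\zeta|<e^\gamma$, and its poles are among those of $(1-\mathcal K)^{-1}$.

The function $G$ has no pole in the open unit disc. Since $f$ is mixing, $g_n\to0$ weakly. Thus for $|\zeta_0|=1$ we have $(1-s)G(s\zeta_0)\to0$ weakly as $s\uparrow1$, and $G$ has no pole on the unit circle either.

Choose $\gamma'\in(0,\gamma)$, independent of $g$, such that $(1-\mathcal K)^{-1}$ has no pole in $1<|\zeta|\le e^{\gamma'}$. Cauchy's formula on the circle $|\zeta|=e^{\gamma'}$ gives $\|g_n\|_2\le Ce^{-\gamma'n}$ for $n\ge0$, uniformly in $g$. By \eqref{eq-corr},
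\[
|\langle U^ng,h\rangle|\le Ce^{-\gamma'n}\|h\|_{C^1}.
\]
This is Theorem~\ref{th-main} for $a=1$. The case $a<1$ follows by mollifying the observables at scale $e^{-\gamma'n/4}$.\qed

\appendix

\section{Proof of Proposition~\ref{prop-templ}}\label{app-templ}

Write $Z=Z^s$, $p_n=f^np$ and $D^*_n=Df^n|_{E^*_p}$. The map $\Phi=\Psi_{fp}^{-1}f\Psi_p$ preserves the $y$-axis, so along this axis $\partial_y\Phi$ has no $x$- or $z$-component. At the point $(0,y,0)$,
\[
\partial_x\Phi^x=D^u_1+O(|y|),\quad\partial_z\Phi^x=O(|y|),\quad\partial_z\Phi^z=D^c_1+O(|y|),\quad\partial_x\Phi^z=c_py+O(|y|^2),
\]
where $c_p$ is linear and uniformly bounded. Also $\Phi^y(0,y,0)=D^s_1y+O(|y|^2)$. Since $E^u$ is invariant, and $Z$ is $\theta$-H\"older with $Z_p(0)=0$, we get
\begin{equation}\label{eq-cohom}
Z_{fp}(D^s_1y)D^u_1=D^c_1Z_p(y)+c_py+O(|y|^{2\theta}).
\end{equation}
Define
\begin{equation}\label{eq-limit}
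\T^s_p(y)=\lim_{n\to\infty}\Big((D^c_n)^{-1}Z_{p_n}(D^s_ny)D^u_n-\sum_{j<n}(D^c_{j+1})^{-1}\,c_{p_j}(D^s_jy)\,D^u_j\Big).
\end{equation}
By \eqref{eq-cohom}, the $n$-th increment is at most $Ce^{\chi(1+2\eps)n}(e^{-\chi(1-\eps)n}|y|)^{2\theta}$, which is summable. This proves convergence and (a). Property (b) is immediate from \eqref{eq-limit}.

The constants are uniform on a $C^3$-neighborhood of $f$, and each term depends continuously on $(f,p,y)$. So the limit is continuous. If $E^u$ is smooth, then $Z_{p_n}$ is linear up to a quadratic error, which disappears in \eqref{eq-limit}. In that case $\T^s_p$ is linear, and it equals $DZ_p(0)$ by (a). This proves (d).

For (c), suppose first that $|y_0|,|y|\le t$, with $t$ small. The coordinate change $\Psi_q^{-1}\Psi_p$ also preserves the $y$-axis. Near $q$, its derivative is within $O(t^\theta)$ of $H^u_{pq}\oplus H^s_{pq}\oplus H^c_{pq}$. The derivative of its $z$-component in the $x$-direction is affine along the axis, up to $O(t^2)$. The computation leading to \eqref{eq-cohom}, together with (a), now gives
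\[
\T^s_q(H^s_{pq}y)H^u_{pq}=H^c_{pq}\T^s_p(y_0+y)+\text{(affine in $y$)}+O(t^{2-O(\eps)}).
\]
For arbitrary $y_0$ and $y$, apply this at $f^np$ and $f^nq$, with $t=Ce^{-\chi(1-\eps)n}$. Pull back using (b) and (S3). The error becomes $O(e^{\chi(1+2\eps)n}t^{2-O(\eps)})$, which tends to $0$. So the expression in (c) is a locally uniform limit of affine maps, and hence is affine.\qed

\section{Proofs of Corollaries~\ref{cor-stable} and \ref{cor-dense}}\label{app-cor}

\begin{proof}[Proof of Corollary~\ref{cor-stable}]
By Proposition~\ref{prop-templ}(d), for $f_0$ the vector $\T^u_p(x)y-\T^s_p(y)x$ is the center component of the bracket of sections of $E^u$ and $E^s$ that extend $x$ and $y$. So $f_0$ has no flat covector, and neither does any $C^3$-close map. By Chow's theorem $f_0$ is accessible. Accessibility of a map whose stable and unstable bundles are $C^1$ persists under $C^1$-small perturbations \cite{PS1}. Thus Theorem~\ref{th-main} applies.
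\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-dense}]
Accessibility holds on a $C^1$-open and dense set \cite{DW}, and (NI) is $C^3$-open. So it suffices to achieve $\fa^s(p)=\{0\}$ at some point by a $C^1$-small perturbation. By the closing lemma \cite{PR}, we may assume that $f$ has a periodic point $p$.

Fix a basis $(e_i)$ of $E^c_p$ and a non-zero $x_0\in E^u_p$. Choose non-zero $y_i\in E^s_p$ such that the points $q_i=\iota_p(y_i)$ and $q_i'=\iota_p(y_i/2)$ lie on pairwise distinct orbits. Let $N_i$ be an endomorphism of $T_{q_i}M$ that vanishes on $E^s\oplus E^c$, maps $E^u$ into $E^c$, and satisfies $N_iH^u_{pq_i}x_0=H^c_{pq_i}e_i$.

For small $t$, let $h$ be a volume preserving diffeomorphism, supported in small balls around the $q_i$, with $h(q_i)=q_i$ and $Dh(q_i)=1+tN_i$. By rescaling a fixed local model, the radii can be taken arbitrarily small while $h$ stays $O(t)$-close to the identity in $C^1$. Put $f'=h\circ f$. For small radii, $f'$ agrees with $f$ near the orbit of $p$ and near the forward orbits of all the $q_i$ and $q_i'$.

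Let $q=\iota_p(y)$ be one of these points. Write the new unstable space at $q$ as a graph over the old one, and let $N_q$ be its $E^c$-component. The two graphs are carried forward by the same derivatives. So \eqref{eq-limit} and (S3) show that the new template is
\[
\T'(y)=\T^s_p(y)+(H^c_{pq})^{-1}N_qH^u_{pq}.
\]
As the radii shrink, the backward orbits of these points are unperturbed for longer and longer times, apart from the factor $Dh(q_i)$ at $q_i$. By the contraction of unstable cones, $N_{q_i}\to tN_i$ and $N_{q_i'}\to0$. Therefore
\[
\big(\T'(y_i)-2\T'(y_i/2)\big)x_0\ \longrightarrow\ \big(\T^s_p(y_i)-2\T^s_p(y_i/2)\big)x_0+te_i.
\]
For all small $t\ne0$, the vectors on the right form a basis of $E^c_p$. Hence so do those on the left, once the radii are small. Every $\xi$ for which $\xi\T'$ is linear annihilates them. So $\fa^s(p)=\{0\}$ for $f'$.
\end{proof}

\begin{thebibliography}{TVV}
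\small
\bibitem[AGY]{AGY} A.~Avila, S.~Gou\"ezel, J.-C.~Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).
\bibitem[ASV]{ASV} A.~Avila, J.~Santamaria, M.~Viana, \emph{Holonomy invariance: rough regularity and applications to Lyapunov exponents}, Ast\'erisque 358 (2013).
\bibitem[BV]{BV} V.~Baladi, B.~Vall\'ee, \emph{Exponential decay of correlations for surface semi-flows without finite Markov partitions}, Proc. Amer. Math. Soc. 133 (2005).
\bibitem[BDV]{BDV} C.~Bonatti, L.~D\'iaz, M.~Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.
\bibitem[BT]{BT} H.~Bruin, D.~Terhesiu, \emph{The Dolgopyat inequality in bounded variation for non-Markov maps}, arXiv preprint, 2016.
\bibitem[BW]{BW} K.~Burns, A.~Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. 171 (2010).
\bibitem[BE]{BE} O.~Butterley, P.~Eslami, \emph{Exponential mixing for skew products with discontinuities}, Trans. Amer. Math. Soc. 369 (2017).
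\bibitem[CL]{CL} M.~Ceki\'c, T.~Lefeuvre, \emph{Semiclassical analysis on principal bundles}, arXiv:2405.14846.
\bibitem[CYZ]{CYZ} S.~Crovisier, D.~Yang, J.~Zhang, \emph{Empirical measures of partially hyperbolic attractors}, Comm. Math. Phys. 375 (2020).
\bibitem[D1]{D1} D.~Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).
\bibitem[D2]{D2} D.~Dolgopyat, \emph{On dynamics of mostly contracting diffeomorphisms}, Comm. Math. Phys. 213 (2000).
\bibitem[D3]{D3} D.~Dolgopyat, \emph{On mixing properties of compact group extensions of hyperbolic systems}, Israel J. Math. 130 (2002).
\bibitem[DW]{DW} D.~Dolgopyat, A.~Wilkinson, \emph{Stable accessibility is $C^1$ dense}, Ast\'erisque 287 (2003).
\bibitem[DZ]{DZ} S.~Dyatlov, J.~Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. 26 (2016).
\bibitem[GPS]{GPS} M.~Grayson, C.~Pugh, M.~Shub, \emph{Stably ergodic diffeomorphisms}, Ann. of Math. 140 (1994).
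\bibitem[HPS]{HPS} M.~Hirsch, C.~Pugh, M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem[KS]{KS} B.~Kalinin, V.~Sadovskaya, \emph{Global rigidity for totally nonsymplectic Anosov $\mathbb Z^k$ actions}, Geom. Topol. 10 (2006).
\bibitem[L]{L} C.~Liverani, \emph{On contact Anosov flows}, Ann. of Math. 159 (2004).
\bibitem[PR]{PR} C.~Pugh, C.~Robinson, \emph{The $C^1$ closing lemma, including Hamiltonians}, Ergodic Theory Dynam. Systems 3 (1983).
\bibitem[PS1]{PS1} C.~Pugh, M.~Shub, \emph{Stably ergodic dynamical systems and partial hyperbolicity}, J. Complexity 13 (1997).
\bibitem[PS2]{PS2} C.~Pugh, M.~Shub, \emph{Stable ergodicity and julienne quasi-conformality}, J. Eur. Math. Soc. 2 (2000).
\bibitem[Sa]{Sa} V.~Sadovskaya, \emph{On uniformly quasiconformal Anosov systems}, Math. Res. Lett. 12 (2005).
\bibitem[Si]{Si} S.~Siddiqi, \emph{Decay of correlations for certain isometric extensions of Anosov flows}, arXiv:1908.08550.
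\bibitem[TVV]{TVV} T.~Tao, A.~Vargas, L.~Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. 11 (1998).
\bibitem[T]{T} M.~Tsujii, \emph{Exponential mixing for generic volume-preserving Anosov flows in dimension three}, J. Math. Soc. Japan 70 (2018).
\bibitem[TZ1]{TZ1} M.~Tsujii, Z.~Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).
\bibitem[TZ2]{TZ2} M.~Tsujii, Z.~Zhang, \emph{Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow}, arXiv:2604.18891.
\bibitem[W]{W} A.~Wilkinson, \emph{Conservative partially hyperbolic dynamics}, Proceedings of the ICM, Hyderabad, 2010.
\end{thebibliography}

\end{document}
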